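\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\SH}{\mathcal{S}_H}
\newcommand{\Dil}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}

\title[Optimal restricted isometry bounds]{Optimal restricted isometry bounds for bounded systems with applications to low-rank recovery}
\author{Claude}
\date{Autonomous unpublished manuscript}

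\begin{document}

\begin{abstract}
We prove a concentration inequality for the quadratic empirical process over the $\ell^1$-ball generated by independent random vectors with bounded coordinates and arbitrary covariance. It implies that $CK^2\delta^{-2}s\log(2s)\log(eN/s)$ random samples of $N$ orthonormal functions bounded by $K$ give the restricted isometry property of order $s$ with constant $\delta$. A matching lower bound shows that this is optimal in $s$, $N$, $K$ and $\delta$ simultaneously. The inequality removes a logarithmic factor from a theorem of Brugiapaglia, Dirksen, Jung and Rauhut on bounded Riesz systems, and it determines the dependence on $\delta$, which Burstein, Iosevich and Krause left open for flat unitary matrices. The proof combines entropic descent with a chaining argument along tangent lines and also works for matrices. As an application, the number of random Pauli measurements needed for the restricted isometry property on $d\times d$ matrices of rank $r$ is shown to be of exact order $\delta^{-2}rd\log(2d)\log(ed/r)$.
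\end{abstract}

\maketitle

\section{Introduction}

Compressive sensing \cite{CT,FR} reconstructs a sparse vector from far fewer linear measurements than its dimension. The usual route to a guarantee that covers all sparse vectors at once is an estimate for the restricted isometry constants of the measurement matrix. In function approximation, and in numerical methods for PDEs based on it, this matrix is obtained by evaluating a system of bounded functions at random points. The system may be orthonormal, but often it is only a Riesz system \cite{BDJR}. For such matrices the number of samples has long been known to be linear in the sparsity up to logarithmic factors, and much effort has gone into identifying these factors.

This paper identifies them. We prove an upper bound for arbitrary bounded random vectors, together with a lower bound that matches it for orthonormal systems in all parameters. We then apply both arguments to low-rank matrices and Pauli measurements.

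\subsection{Main results}

The restricted isometry constant of order $s$ of $A\in\C^{m\times N}$ is
\[
\delta_s(A):=\sup\big\{\big|\|Af\|_2^2-1\big| : \|f\|_2=1,\ f\text{ has at most $s$ nonzero entries}\big\}.
\]
Given random vectors $X_1,\dots,X_m$, we write $\|f\|_X^2:=\frac1m\sum_{i=1}^m\E|\inner{f}{X_i}|^2$. Our main result is the following.

\begin{thm}\label{thm:main}
There is an absolute constant $c_0>0$ with the following property. Let $K,L>0$ and let $X_1,\dots,X_m$ be independent random vectors in $\C^N$ such that
\begin{equation}\label{eq:hyp}
\max_{i\in[m]}\|X_i\|_\infty\le K\quad\text{almost surely},\qquad
\max_{j\in[N]}\frac1m\sum_{i=1}^m\E|\inner{X_i}{e_j}|^2\le L^2 .
\end{equation}
Let $s>0$, $t\in[1,N]$, $\delta\in(0,1)$ and suppose that
\begin{equation}\label{eq:m}
m\ge c_0\,K^2\delta^{-2}s\,\log(e+sL^2)\log(eN/t).
\end{equation}
Then, with probability at least $1-\exp(-\delta^2m/(88sK^2))$, every $f\in\C^N$ satisfies
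\begin{equation}\label{eq:main}
\Big|\frac1m\sum_{i=1}^m|\inner{f}{X_i}|^2-\|f\|_X^2\Big|
\le\delta\max\Big\{\|f\|_X^2,\ \frac{\|f\|_1^2}{s},\ \frac{t\|f\|_2^2}{s}\Big\}.
\end{equation}
\end{thm}

\begin{rem}\label{rem:compare}
The choice $L=K$, $t=1$ is always allowed. For every $T\subseteq\{f:\|f\|_1\le\sqrt s\}$ it bounds the left-hand side of \eqref{eq:main} on $T$ by $\delta(1+\sup_{f\in T}\|f\|_X^2)$, provided that
\[
m\gtrsim K^2\delta^{-2}s\log(e+sK^2)\log(eN).
\]
Up to a constant rescaling of $\delta$, this is the conclusion of the main theorem of Brugiapaglia, Dirksen, Jung and Rauhut \cite[Theorem 1.1]{BDJR}, where it is obtained for identically distributed vectors under the condition $m\gtrsim K^2\delta^{-2}s\log^2(sK^2/\delta)\log(eN)$.
\end{rem}

Let $\psi_1,\dots,\psi_N$ be functions on a probability space $(\Omega,\mu)$, and let $\omega_1,\dots,\omega_m$ be independent points with law $\mu$. The associated sampling matrix is
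\begin{equation}\label{eq:A}
A=m^{-1/2}\big(\psi_j(\omega_i)\big)_{i\in[m],\,j\in[N]}.
\end{equation}
For orthonormal systems Theorem~\ref{thm:main} gives the exact order of the sample complexity.

\begin{thm}\label{thm:bos}
There are absolute constants $c,C>0$ with the following property. Let $2\le s\le N$ be integers, $K\ge1$, $0<\delta\le1/4$, $0<\eta\le1/64$, and set
\[
m_*=K^2\delta^{-2}s\,\big(\log(2s)\log(eN/s)+\log(1/\eta)\big).
\]
\begin{enumerate}
\item[(i)] If $m\ge Cm_*$, then $\PP(\delta_s(A)>\delta)\le\eta$ for every orthonormal system with $\max_j\|\psi_j\|_{L^\infty}\le K$.
\item[(ii)] There is such a system for which $\PP(\delta_s(A)>\delta)>\eta$ whenever $m<cm_*$. For $K=1$ it consists of Walsh functions.
\end{enumerate}
\end{thm}

We recall the earlier estimates, first for fixed $K$ and $\delta$. Cand\`es and Tao \cite{CT} proved that $s\log^6N$ samples suffice, up to a constant. This was lowered to $s\log^2s\log N\log(s\log N)$ by Rudelson and Vershynin \cite{RV}, to $s\log^3s\log N$ by Cheraghchi, Guruswami and Velingker \cite{CGV}, to $s\log s\log^2N$ by Bourgain \cite{Bou}, and to $s\log^2s\log N$ by Haviv and Regev \cite{HR}. The last bound was extended to general bounded random vectors in \cite{BDJR}. B\l asiok, Lopatto, Luh, Marcinek and Rao \cite{BLLMR} showed that the Walsh matrix requires $s\log s\log(N/s)$ rows if $\min\{s,N/s\}$ exceeds a power of $\log N$.

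The closest work is the recent paper of Burstein, Iosevich and Krause \cite{BIK}. For flat unitary matrices, that is, for $K=1$ and the uniform measure on $N$ points, they prove that
\[
m\gtrsim\delta^{-5}s\log(2s/\delta)\log(2eN/s)
\]
rows suffice. They were thus the first to reach the optimal order for such matrices at fixed $\delta$. They remark that further work would replace $\delta^{-5}$ by $\delta^{-2}\log(2/\delta)$, and they state that the sharp dependence on $\delta$ is open.

Theorems~\ref{thm:main} and~\ref{thm:bos} go beyond these results in three respects. First, the dependence on $\delta$ is exactly $\delta^{-2}$, with no logarithm of $1/\delta$. This also holds in the Bernoulli sampling model of \cite{BIK}, see Remark~\ref{rem:selectors}. Second, neither flatness nor orthogonality is needed, and for orthonormal systems the dependence on $K$ is exactly $K^2$. Third, the lower bound includes the factor $K^2\delta^{-2}$ and covers the whole range $2\le s\le N$. Optimality refers to the class of all bounded systems. We do not decide whether a particular system, such as the Fourier system of prime order, can do with fewer samples.

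Theorem~\ref{thm:main} is the diagonal case of an inequality for matrices, Theorem~\ref{thm:matrix}. We apply the latter to Pauli measurements of $d\times d$ matrices of rank $r$. Liu \cite{Liu} proved the restricted isometry property for $m\gtrsim\delta^{-2}rd\log^6d$, and this is still the bound given in the recent survey \cite{QWZ}. Theorem~\ref{thm:pauli} shows that the correct order is $\delta^{-2}rd\log(2d)\log(ed/r)$.

Our proof takes from \cite{BIK} the idea of approximating a vector by multiplicative updates, recording the updates, and charging those of all scales to one relative entropy. Sorting coordinates by size and tolerating a few exceptional ones goes back to \cite{Bou,HR,BDJR}. We add two ingredients. The first is to approximate the square function by its \emph{tangent lines}. The increments of the resulting chain depend affinely on the unknown vector, so their suprema can be estimated by duality, while their size is quadratic in the approximation error. This makes the whole construction independent of $\delta$. The second is to choose the updated coordinate at random and to adapt the step length to its variance. This keeps $m$ and $K$ out of the logarithms. The random records are handled by a change of measure, in the spirit of PAC-Bayesian chaining \cite{AB}.

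\subsection{Organization of the paper}

Section~\ref{sec:riesz} draws the consequences of Theorem~\ref{thm:main} for sparse recovery and proves Theorem~\ref{thm:bos}. Section~\ref{sec:lowrank} treats low-rank matrices. Section~\ref{sec:proof} proves Theorem~\ref{thm:main} and its matrix version, and uses no result from the preceding sections.

\subsection{Notation}

We write $[N]=\{1,\dots,N\}$ and $x_+=\max\{x,0\}$, and $e_1,\dots,e_N$ is the standard basis. For matrices, $\|\cdot\|_1$, $\|\cdot\|_2$ and $\|\cdot\|_\infty$ are the nuclear, Frobenius and operator norms, $\inner{F}{X}=\tr(FX^*)$, and $\preceq$ is the semidefinite order. On diagonal matrices these agree with the corresponding notions for vectors. The letters $c,C$ denote positive absolute constants, and $a\lesssim b$ means $a\le Cb$. By $(\varepsilon_i)$ and $\gamma=(\gamma_i)$ we denote independent symmetric signs and independent standard Gaussian variables, independent of everything else.

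\section{Sparse recovery in bounded Riesz systems}\label{sec:riesz}

\subsection{Subsampled bounded Riesz systems}

\begin{defn}
The functions $\psi_1,\dots,\psi_N$ form a \emph{bounded Riesz system} with constants $K$ and $0<c_\psi\le C_\psi$ if $\max_j\|\psi_j\|_{L^\infty}\le K$ and
\begin{equation}\label{eq:riesz}
c_\psi\|f\|_2^2\le\Big\|\sum_jf_j\psi_j\Big\|_{L^2}^2\le C_\psi\|f\|_2^2\qquad\text{for all }f\in\C^N.
\end{equation}
\end{defn}

\begin{thm}\label{thm:riesz}
Let $A$ be the sampling matrix \eqref{eq:A} of a bounded Riesz system. Let $s\in[N]$, $\delta,\eta\in(0,1)$ and
\begin{equation}\label{eq:mriesz}
m\ge C\,\frac{K^2}{c_\psi}\,\delta^{-2}s\,\Big(\log\Big(\frac{2sC_\psi}{c_\psi}\Big)\log\Big(\frac{eN}{s}\Big)+\log\frac1\eta\Big).
\end{equation}
Then, with probability at least $1-\eta$, all $f$ with $\|f\|_1\le3\sqrt s\|f\|_2$ satisfy
\[
(1-\delta)\Big\|\sum_jf_j\psi_j\Big\|_{L^2}^2\le\|Af\|_2^2\le(1+\delta)\Big\|\sum_jf_j\psi_j\Big\|_{L^2}^2 .
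\]
If \eqref{eq:riesz} is assumed only for $s$-sparse $f$, the conclusion holds for all $s$-sparse $f$.
\end{thm}

\begin{proof}
Let $X_i=(\overline{\psi_j(\omega_i)})_{j\in[N]}$, so that $\|f\|_X=\|\sum_jf_j\psi_j\|_{L^2}$. Apply Theorem~\ref{thm:main} with $L^2=C_\psi$ and with $(9s/c_\psi,s)$ in place of $(s,t)$. For the vectors in question the last two entries of the maximum in \eqref{eq:main} are at most $c_\psi\|f\|_2^2\le\|f\|_X^2$.
\end{proof}

The case $c_\psi=C_\psi=1$ gives Theorem~\ref{thm:bos}(i). We also obtain a sharper form of the recovery guarantee \cite[Theorem 2.6]{BDJR}.

\begin{cor}
Assume \eqref{eq:riesz} and \eqref{eq:mriesz} with $\delta=1/2$. With probability at least $1-\eta$ the following holds for all $f\in\C^N$ and $y=Af+e$ with $\|e\|_2\le\zeta$. Every minimizer $f^\#$ of $\|z\|_1$ subject to $\|Az-y\|_2\le\zeta$ satisfies
\[
\|f-f^\#\|_2\lesssim s^{-1/2}\min_{z\ s\text{-sparse}}\|f-z\|_1+c_\psi^{-1/2}\zeta .
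\]
\end{cor}

\begin{proof}
Let $v\in\C^N$ and $|S|\le s$. If $\|v_S\|_2>\|v_{S^c}\|_1/(2\sqrt s)$, then $\|v\|_1\le3\sqrt s\|v\|_2$, so $\|Av\|_2^2\ge c_\psi\|v\|_2^2/2$ on the event of Theorem~\ref{thm:riesz}. Hence in every case
\[
\|v_S\|_2\le\frac{\|v_{S^c}\|_1}{2\sqrt s}+\sqrt{2/c_\psi}\,\|Av\|_2 .
\]
This is the $\ell^2$-robust null space property, which implies the stated error bound by \cite[Theorem 4.22]{FR}.
\end{proof}

\begin{rem}[Coherence-based sampling and weights]
Let $B\in\C^{M\times N}$ satisfy $c_B\|f\|_2^2\le\|Bf\|_2^2\le C_B\|f\|_2^2$ for $s$-sparse $f$, and let $\nu_i\ge\max_j|B_{ij}|^2$ be positive. Theorem~\ref{thm:riesz} applies to $\mu(i)=\nu_i/\|\nu\|_1$ and $\psi_j(i)=B_{ij}/\sqrt{\mu(i)}$, with $K^2=\|\nu\|_1$, $c_\psi=c_B$ and $C_\psi=C_B$. This is the sampling scheme of the \textsf{CORSING} method for PDEs \cite[Section 3]{BDJR}.

If instead $|\inner{X_i}{e_j}|\le w_j$ for positive weights $w_j$, divide the $j$-th coordinate of $X_i$ by $w_j$ and multiply that of $f$ by $w_j$. Theorem~\ref{thm:main} then holds with $K=L=t=1$ and right-hand side $\delta\max\{\|f\|_X^2,(\sum_jw_j|f_j|)^2/s\}$.
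\end{rem}

\subsection{A matching lower bound}

As in \cite{BLLMR}, the obstruction is that one of very many subspaces receives too few samples. We quantify it through the second moment of a likelihood ratio, a standard device in combinatorial testing \cite{ABDL}.

\begin{lem}\label{lem:lower}
Let $(\Omega,\mu)$ be a finite probability space and $\mathcal W$ a nonempty family of sets of measure $p\in(0,1/2]$. For each $W\in\mathcal W$ let $h_W:\Omega\to[-1,1]$ satisfy
\begin{equation}\label{eq:h1}
\int h_W\,d\mu=0,\qquad\int_Wh_W\,d\mu\ge p/3,\qquad\int h_W^2\,d\mu\le p .
\end{equation}
Suppose that there are $\Lambda>0$ and integers $y=y(W,W')\ge0$ such that, for independent uniform $W,W'\in\mathcal W$,
\begin{equation}\label{eq:h2}
\int h_Wh_{W'}\,d\mu\le\frac{3py}{\Lambda},\qquad\PP(y=l)\le4\cdot2^{-l/2}\quad(l\ge1).
\end{equation}
Let $0<\delta\le1/4$ and $0<\eta\le1/64$. Let $\mathcal E$ be the event that $|\{i\in[m]:\omega_i\in W\}|<(1-\delta)mp$ for some $W\in\mathcal W$. If $\PP(\mathcal E)\le\eta$, then
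\[
m\gtrsim\delta^{-2}p^{-1}\big(\Lambda+\log(1/\eta)\big).
\]
\end{lem}

\begin{proof}
Set $L_W=\prod_{i=1}^m(1-4\delta h_W(\omega_i))$. Under the probability measure $L_W\,d\PP$ the number of samples in $W$ is binomial, with success probability $p'\le(1-4\delta/3)p<1/2$. It is at most $mp'$ with probability at least $1/4$. This is clear for $m=1$. For $m\ge2$, apply to the complementary count the theorem of \cite{GM}: a binomial variable with $m$ trials and success probability greater than $1/m$ is at least its mean with probability greater than $1/4$. Thus $\E[L_W\one_{\mathcal E}]\ge1/4$ for every $W$. Moreover,
\[
\E[L_WL_{W'}]=\Big(1+16\delta^2\int h_Wh_{W'}\,d\mu\Big)^m\le\exp\Big(\frac xp\int h_Wh_{W'}\,d\mu\Big),\qquad x:=16\delta^2mp .
\]
The Cauchy--Schwarz inequality, applied to a single $L_W$ and to the average of all $L_W$, gives
\[
\frac1{16}\le\eta\,e^x\qquad\text{and}\qquad\frac1{16}\le\eta\,\E e^{3xy/\Lambda}.
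\]
The first inequality yields $x\ge\frac13\log(1/\eta)$. The second yields $\E e^{3xy/\Lambda}\ge4$. But $\E e^{cy}\le1+4\sum_{l\ge1}2^{-l/2}(e^{cl}-1)<4$ for a small absolute constant $c$, so $x\ge c\Lambda/3$.
\end{proof}

We shall use twice that $\F_2^k$ has at most $4\cdot2^{j(k-j)}$ subspaces of dimension $j$, and that $(j+1)^22^{-j}\le3$ for all integers $j\ge0$.

\begin{proof}[Proof of Theorem~\ref{thm:bos}(ii)]
Let $n=\lfloor\log_2N\rfloor$, $k=\lfloor\log_2s\rfloor\ge1$ and $a=n-k+1$. Let $G=\F_2^{\lceil\log_2N\rceil}$, and let $\Omega$ consist of $G$ and one more point. The measure $\mu$ spreads mass $K^{-2}$ uniformly over $G$ and gives the rest to the extra point. Choose $N$ characters of $G$, including all that depend only on the first $n$ coordinates. Multiplied by $K$ and extended by zero, they form an orthonormal system bounded by $K$.

Write the first $n$ coordinates of a point of $G$ as $(x,z)\in\F_2^{a-1}\times\F_2^k$. Let $\mathcal W$ consist of the sets $W=\{z=Mx+b\}\subseteq G$ with $M\in\F_2^{k\times(a-1)}$ and $b\in\F_2^k$. They have measure $p=K^{-2}2^{-k}$. On $G$, the function $\one_W=\prod_{l=1}^k\frac12(1+(-1)^{(z+Mx+b)_l})$ is a combination of $2^k\le s$ of the chosen characters. The coefficient vector $f$ of $p^{-1/2}\one_W$ is therefore an $s$-sparse unit vector, and $\|Af\|_2^2=|\{i:\omega_i\in W\}|/(mp)$. So $\mathcal E$ implies $\delta_s(A)>\delta$.

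The functions $h_W=\one_W-2^{-k}\one_G$ satisfy \eqref{eq:h1}, and
\[
\int h_Wh_{W'}\,d\mu=\mu(W\cap W')-2^{-k}p .
\]
Let $j$ be the rank of the uniformly distributed $k\times a$ matrix $(M-M'\mid b-b')$, and set $y=(k-j)(a-j)$ and $\Lambda=ka$. If $W\cap W'\neq\emptyset$, then $M-M'$ also has rank $j$, so that $j<a$ and $\mu(W\cap W')=2^{-j}p$. Hence the integral is nonpositive if $y=0$. If $y\ge1$, then $\Lambda\le(j+1)^2y$, and the integral is at most $2^{-j}p\le3py/\Lambda$. A positive value of $y$ determines $j$, and by a union bound over column spaces the rank equals $j$ with probability at most $4\cdot2^{j(k-j)}2^{-(k-j)a}=4\cdot2^{-y}$. This proves \eqref{eq:h2}. Since $p^{-1}\ge K^2s/2$ and $\Lambda\gtrsim\log(2s)\log(eN/s)$, Lemma~\ref{lem:lower} completes the proof.
\end{proof}

\begin{rem}[Bernoulli sampling]\label{rem:selectors}
Let $U\in\C^{N\times N}$ have rows $u_i$, with $U^*U=N\,\Id$ and $|U_{ij}|\le K$. Keep each row independently with probability $m/N$ and divide by $\sqrt m$. If $\chi_i$ are the selectors, Theorem~\ref{thm:main} applies to the $N$ vectors $\sqrt{N/m}\,\chi_i\overline{u_i}$, with uniform bound $K\sqrt{N/m}$ and $L=1$. So Theorem~\ref{thm:bos}(i) holds in this model.

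Part (ii) holds as well, for the Walsh matrix and $m\le N/2$. In the proof of Lemma~\ref{lem:lower}, let $L_W$ be the likelihood ratio of selecting each $\omega$ with probability $\frac mN(1-4\delta h_W(\omega))$. As $h_W$ is constant on $W$, the count in $W$ is again binomial, with success probability below $1/2$ and mean below $(1-\delta)mp$. Now $\E[L_WL_{W'}]=\prod_\omega(1+16\delta^2\frac m{N-m}h_W(\omega)h_{W'}(\omega))$, which multiplies $x$ by $N/(N-m)\le2$.
\end{rem}

\section{Application to low-rank matrix recovery}\label{sec:lowrank}

\subsection{The matrix inequality}

In low-rank recovery the nuclear norm takes over the role of the $\ell^1$-norm. The following statement is proved in Section~\ref{sec:proof}. Restricted to diagonal matrices, it is Theorem~\ref{thm:main}.

\begin{thm}\label{thm:matrix}
Let $K,L>0$ and let $X_1,\dots,X_m$ be independent random matrices in $\C^{N\times N}$ with $\|X_i\|_\infty\le K$ almost surely and
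\[
\frac1m\sum_{i=1}^m\E X_iX_i^*\preceq L^2\,\Id,\qquad\frac1m\sum_{i=1}^m\E X_i^*X_i\preceq L^2\,\Id .
\]
Let $s>0$, $t\in[1,N]$ and $\delta\in(0,1)$ satisfy \eqref{eq:m}. Then, with probability at least $1-\exp(-\delta^2m/(88sK^2))$, inequality \eqref{eq:main} holds for all $f\in\C^{N\times N}$.
\end{thm}

\subsection{Pauli measurements}

Let $d=2^n$ with $n\ge1$. The Pauli matrices $P_x$, $x\in\F_2^{2n}$, are the $n$-fold tensor products of the four $2\times2$ Pauli matrices. They are Hermitian and unitary, $P_0=\Id$, and $(d^{-1/2}P_x)_x$ is an orthonormal basis of $\C^{d\times d}$. The product $P_xP_{x'}$ is a unimodular multiple of $P_{x+x'}$, and the two factors commute exactly when the standard symplectic form vanishes on $(x,x')$. For independent uniform $\omega_1,\dots,\omega_m\in\F_2^{2n}$ let
\[
\Delta_r:=\sup\Big\{\Big|\frac dm\sum_{i=1}^m|\inner{F}{P_{\omega_i}}|^2-1\Big| : \|F\|_2=1,\ \operatorname{rank}F\le r\Big\}.
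\]
Bounds on these constants give uniform recovery of low-rank quantum states by nuclear norm minimization \cite{Liu}.

\begin{thm}\label{thm:pauli}
Let $r\in[d]$, $0<\delta\le1/4$, $0<\eta\le1/64$, and set
\[
m_*=\delta^{-2}rd\,\big(\log(2d)\log(ed/r)+\log(1/\eta)\big).
\]
Then $\PP(\Delta_r>\delta)\le\eta$ if $m\ge Cm_*$, and $\PP(\Delta_r>\delta)>\eta$ if $m<cm_*$.
\end{thm}

The lower bound is witnessed by stabilizer projections, which Gross \cite{Gross} used to prove a lower bound of order $d\log d$ in rank one.

\begin{proof}
For the upper bound, apply Theorem~\ref{thm:matrix} to $X_i=\sqrt d\,P_{\omega_i}$ with $K^2=L^2=d$ and $s=t=r$. Here $\|F\|_X=\|F\|_2$ and $\log(e+rd)\lesssim\log(2d)$, and $\|F\|_1^2\le r\|F\|_2^2$ if $F$ has rank at most $r$.

For the lower bound let $k=\max\{1,n-\lfloor\log_2r\rfloor\}$, so that $r/2\le2^{n-k}\le r$. Let $\mu$ be uniform on $\Omega=\F_2^{2n}$, and let $\mathcal W$ be the family of $k$-dimensional isotropic subspaces. They have measure $p=2^{k-2n}$. If $x_1,\dots,x_k$ is a basis of $W\in\mathcal W$, then
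\[
\Pi=\prod_{l=1}^k\tfrac12(\Id+P_{x_l})=2^{-k}\sum_{x\in W}\pm P_x
\]
is an orthogonal projection of rank $2^{n-k}$. The matrix $F=\Pi/\|\Pi\|_2$ satisfies $d|\inner{F}{P_x}|^2=\one_W(x)/p$. So the event $\mathcal E$ of Lemma~\ref{lem:lower} implies $\Delta_r>\delta$.

Let $h_W=\one_{W\setminus\{0\}}-\beta\one_{\Omega\setminus\{0\}}$ with $\beta=(2^k-1)/(4^n-1)\le1/3$. This function has mean zero, and the other two integrals in \eqref{eq:h1} equal $(1-\beta)(1-2^{-k})p\in[p/3,p]$. Set $j=\dim(W\cap W')$, $y=j(n-k+j)$ and $\Lambda=nk$. Then $\int h_Wh_{W'}\,d\mu\le(2^j-1)2^{-k}p$. This bound vanishes for $j=0$. For $j\ge1$ it is at most $3py/\Lambda$, because $\Lambda\le(k-j+1)^2y$.

There are $\prod_{i=0}^{j-1}(2^{2n-i}-2^i)$ linearly independent $j$-tuples with isotropic span, and the symplectic group acts transitively on them by Witt's theorem. A fixed such tuple therefore lies in $W'$ with probability
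\[
\prod_{i=0}^{j-1}\frac{2^k-2^i}{2^{2n-i}-2^i}\le2^{j(k-2n)+j(j-1)/2}.
\]
By a union bound over the subspaces of $W$, the intersection has dimension $j$ with probability at most $4\cdot2^{-2j(n-k)-j(j+1)/2}\le4\cdot2^{-y/2}$. As $y$ determines $j$, this proves \eqref{eq:h2}. Lemma~\ref{lem:lower} applies with $p^{-1}\ge rd/2$ and $\Lambda\gtrsim\log(2d)\log(ed/r)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We prove the more general Theorem~\ref{thm:matrix}. A \emph{state} is a positive semidefinite $n\times n$ matrix of trace one. A reader interested only in vectors may think of probability distributions on $[n]$. For states $\rho,q$ with $q$ positive definite, the relative entropy $D(\rho\|q)=\tr\rho(\log\rho-\log q)$ is nonnegative by Klein's inequality. We fix $H\ge1$ and put
\[
\pi=\Id/n,\qquad\SH=\{\rho\text{ a state}:D(\rho\|\pi)\le H\}.
\]
Throughout, $A_1,\dots,A_m$ are Hermitian $n\times n$ matrices with $\|A_i\|_\infty\le1$, and
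\[
g_\rho=\big(\tr(\rho A_i)\big)_{i\in[m]}\in[-1,1]^m .
\]

We use the Golden--Thompson inequality $\tr e^{B+B'}\le\tr(e^Be^{B'})$ for Hermitian matrices and the following two results. By \cite[Lemma 3.4]{Tropp}, independent random Hermitian matrices with finite exponential moments satisfy
\begin{equation}\label{eq:tropp}
\E\tr\exp\Big(\sum_iB_i\Big)\le\tr\exp\Big(\sum_i\log\E e^{B_i}\Big).
\end{equation}
Next, let $\xi_i$ be independent and let $Z=\sup_\phi\sum_i\phi_i(\xi_i)$ over a countable class, where each $\phi_i(\xi_i)$ is centered, takes values in $[-1,1]$, and $\sum_i\E\phi_i(\xi_i)^2\le\sigma^2$. Talagrand's inequality in the form of Klein and Rio \cite[Theorem 1.1]{KR} states that
\begin{equation}\label{eq:KR}
\PP(Z\ge\E Z+x)\le\exp\Big(-\frac{x^2}{2\sigma^2+4\E Z+3x}\Big)\qquad(x>0).
\end{equation}
By continuity, all suprema below can be restricted to countable sets.

We begin with three estimates for linear processes.

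\begin{lem}\label{lem:linear}
If the $A_i$ are deterministic and $b\in\R^m$, then
\begin{equation}\label{eq:lin1}
\E\sup_{\rho\in\SH}\sum_i\gamma_ib_ig_\rho(i)\le\sqrt{2H}\,\|b\|_2 .
\end{equation}
If the $A_i$ are random and independent with $\sum_i\E A_i^2\preceq v\,\Id$, $v>0$, then
\begin{equation}\label{eq:lin2}
\E\sup_{\rho\in\SH}\sum_i\tr(\rho A_i^2)\le H+2v,\qquad
\E\sup_{\rho\in\SH}\Big|\sum_i\varepsilon_ig_\rho(i)\Big|\le3\sqrt{Hv}+3H .
\end{equation}
\end{lem}

\begin{proof}
For Hermitian $B$ and $\rho\in\SH$, the inequality $D(\rho\|e^B/\tr e^B)\ge0$ gives $\tr(\rho B)\le H+\log(n^{-1}\tr e^B)$. Together with \eqref{eq:tropp} this shows that
\[
\E\exp\Big(\sup_{\rho\in\SH}\sum_i\tr(\rho B_i)\Big)\le e^{H+u}\qquad\text{whenever}\qquad\sum_i\log\E e^{B_i}\preceq u\,\Id .
\]
For $B_i=\theta\gamma_ib_iA_i$ we may take $u=\theta^2\|b\|_2^2/2$. Jensen's inequality and optimization over $\theta>0$ give \eqref{eq:lin1}. In the other two cases use $\log M\preceq M-\Id$. For $B_i=A_i^2$ we may take $u=2v$, since $e^x-1\le2x$ on $[0,1]$. For $B_i=\pm\theta\varepsilon_iA_i$ with $0<\theta\le1$ we may take $u=\theta^2v$, since $\cosh x-1\le x^2$ on $[-1,1]$. The last expectation in \eqref{eq:lin2} is thus at most $(\log2+H+\theta^2v)/\theta$, and we choose $\theta=\min\{1,\sqrt{H/v}\}$.
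\end{proof}

Small values of $g_\rho$ will be handled by the contraction principle. For the large values we fix $\tau\in(0,1]$ and set
\[
\Phi(x)=(|x|-\tau)_+^2 .
\]
The core of the proof is the following bound for a Bernoulli process.

\begin{thm}\label{thm:bernoulli}
Let the $A_i$ be deterministic, $T\subseteq\SH$ and $R,V>0$. Assume that $\|g_\rho\|_2\le R$ for all $\rho\in T$ and that $\sum_i\tr(qA_i^2)\le V$ for all $q\in\SH$. Then
\[
\E\sup_{\rho\in T}\Big|\sum_{i=1}^m\varepsilon_i\Phi(g_\rho(i))\Big|\lesssim R\sqrt{H\ell},\qquad\text{where }\ \ell=\log(e/\tau)+\log(1+V/R^2).
\]
\end{thm}

We first show how it implies the main results.

\begin{cor}\label{cor:states}
Let the $A_i$ be random and independent, $T\subseteq\SH$, $\sigma,v>0$ and $\delta\in(0,1)$. Assume that $\sum_i\E A_i^2\preceq v\,\Id$, that $\E\|g_\rho\|_2^2\le\sigma^2$ for all $\rho\in T$, and that
\[
\sigma^2\ge C\delta^{-2}H\ell_0,\qquad\ell_0:=\log(e+v/\sigma^2).
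\]
Then $Z=\sup_{\rho\in T}\big|\|g_\rho\|_2^2-\E\|g_\rho\|_2^2\big|$ satisfies $\PP(Z>\delta\sigma^2)\le\exp(-\delta^2\sigma^2/22)$.
\end{cor}

\begin{proof}
Let $\tau=\min\{1,\sigma/\sqrt v\}$. The function $x^2-\Phi(x)$ is $2\tau$-Lipschitz and vanishes at zero. By symmetrization and contraction \cite[Lemma 6.3 and Theorem 4.12]{LT},
\[
\E Z\le8\tau\,\E\sup_{\rho\in T}\Big|\sum_i\varepsilon_ig_\rho(i)\Big|+2\,\E\sup_{\rho\in T}\Big|\sum_i\varepsilon_i\Phi(g_\rho(i))\Big| .
\]
By \eqref{eq:lin2} and $H\le\sigma^2$, the first term is $\lesssim\sigma\sqrt H$. For the second, condition on the $A_i$ and apply Theorem~\ref{thm:bernoulli} with $R^2=\sigma^2+Z$ and $V=H+\sup_{q\in\SH}\sum_i\tr(qA_i^2)$. By \eqref{eq:lin2} and Jensen's inequality,
\[
\E\ell\le\log(e/\tau)+\log(1+\E V/\sigma^2)\le\log(e/\tau)+\log(3+2v/\sigma^2)\lesssim\ell_0 .
\]
The Cauchy--Schwarz inequality now gives $\E Z\lesssim\sqrt{(\sigma^2+\E Z)H\ell_0}$. For large $C$, the finite number $z=\E Z/\sigma^2$ therefore satisfies $z\le\frac\delta3\sqrt{1+z}\le\frac\delta3(1+z)$, so $z\le\delta/2$. Apply \eqref{eq:KR} to $\pm(g_\rho(i)^2-\E g_\rho(i)^2)$ with $x=\delta\sigma^2/2$, noting that $\sum_i\E g_\rho(i)^4\le\sigma^2$.
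\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:matrix}]
Let $n=2N$. For $G\in\C^{N\times N}$ let $\Dil(G)=\left(\begin{smallmatrix}0&G\\G^*&0\end{smallmatrix}\right)$. Its eigenvalues are the singular values of $G$ and their negatives, and $|\Dil(G)|$ is block diagonal. If $\|G\|_1\le1$, then
\[
\rho_G=\tfrac12\big(\Dil(G)+|\Dil(G)|\big)+(1-\|G\|_1)\pi
\]
is consequently a state, with
\[
\tr\big(\rho_G\Dil(X)\big)=\operatorname{Re}\inner{G}{X},\qquad\tr\rho_G^2=\|G\|_2^2+\frac{1-\|G\|_1^2}{n}.
\]
By concavity of the logarithm, $D(\rho_G\|\pi)\le\log(n\tr\rho_G^2)\le\log(1+2N\|G\|_2^2)$.

Let $\mathcal B$ be the set of matrices $f$ for which the maximum in \eqref{eq:main} is at most one. Then $T=\{\rho_{f/\sqrt s}:f\in\mathcal B\}$ lies in $\SH$ for $H=\log(3N/t)$. We apply Corollary~\ref{cor:states} with $\delta/2$ in place of $\delta$ and
\[
A_i=\Dil(X_i)/K,\qquad\sigma^2=m/(sK^2),\qquad v=mL^2/K^2 .
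\]
Since $\Dil(X)^2$ is block diagonal with blocks $XX^*$ and $X^*X$, and $v/\sigma^2=sL^2$, its hypotheses follow from those of Theorem~\ref{thm:matrix}. With the stated probability we obtain
\[
\Big|\frac1m\sum_{i=1}^m\Big((\operatorname{Re}\inner{f}{X_i})^2-\E(\operatorname{Re}\inner{f}{X_i})^2\Big)\Big|\le\frac\delta2\qquad\text{for all }f\in\mathcal B .
\]
As $\mathcal B$ is invariant under multiplication by unimodular scalars, the same holds for the imaginary parts. Adding the two bounds gives \eqref{eq:main} by homogeneity.
\end{proof}

It remains to prove Theorem~\ref{thm:bernoulli}, whose hypotheses are in force from now on. Zero matrices contribute nothing, so we assume that all $A_i$ are nonzero. We write $\lambda_k=2^{-k}$.

\subsection{Entropic descent}

We use a matrix exponentiated gradient step \cite{TRW}, followed by a return to $\SH$. Let $q\in\SH$ be positive definite, $i\in[m]$, $\zeta\in\{-1,1\}$ and $\lambda\in(0,1]$. Put
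\begin{equation}\label{eq:step}
\nu=\tr(qA_i^2)\in(0,1],\qquad\theta=\log(1+\lambda/\nu),\qquad B=\log q+\theta\zeta A_i,\qquad q^{(\alpha)}=\frac{e^{\alpha B}}{\tr e^{\alpha B}} .
\end{equation}
Note that $q^{(0)}=\pi$. The \emph{update} of $q$ by $(i,\zeta)$ at scale $\lambda$ is $q^+=q^{(\alpha)}$, where $\alpha$ is the largest number in $[0,1]$ with $q^{(\alpha)}\in\SH$. It is again positive definite.

\begin{lem}\label{lem:step}
If $\rho\in\SH$ and $\zeta(g_\rho(i)-g_q(i))\ge\lambda$, then
\[
D(\rho\|q)-D(\rho\|q^+)\ge\theta\lambda/2\ge\lambda^2/4 .
\]
\end{lem}

\begin{proof}
Comparing power series gives $e^{\theta x}\le1+\theta x+\frac\theta2(e^\theta-1)x^2$ for $|x|\le1$. Since $(e^\theta-1)\nu=\lambda$, the Golden--Thompson inequality yields
\[
\tr e^B\le\tr(qe^{\theta\zeta A_i})\le1+\theta\zeta g_q(i)+\theta\lambda/2 .
\]
Therefore
\[
D(\rho\|q)-D(\rho\|q^{(1)})=\theta\zeta g_\rho(i)-\log\tr e^B\ge\theta\lambda/2 .
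\]
Also $\theta\ge\log(1+\lambda)\ge\lambda/2$. This settles the case $\alpha=1$.

If $\alpha<1$, then $D(q^+\|\pi)=H$ by continuity, and in particular $\alpha>0$. The function
\[
\varphi(\beta)=D(\rho\|q^{(\beta)})=\tr(\rho\log\rho)-\beta\tr(\rho B)+\log\tr e^{\beta B}
\]
is convex. As $\alpha B-\log q^+$ is a multiple of the identity,
\[
\alpha\varphi'(\alpha)=\tr\big((q^+-\rho)\log q^+\big)=D(q^+\|\pi)-D(\rho\|\pi)+D(\rho\|q^+)\ge0 .
\]
Hence $\varphi(\alpha)\le\varphi(1)$, and the claim follows.
\end{proof}

\subsection{Random records}

\begin{defn}
A \emph{record of depth $k\ge1$} is a finite word made of letters $(i,\zeta)\in[m]\times\{-1,1\}$ and exactly $k$ stars, which ends with a star. Its $j$-th \emph{block} consists of the letters preceded by exactly $j-1$ stars.
\end{defn}

A record $w$ is read from left to right, starting from the state $\pi$. A letter in block $j$ updates the current state at scale $\lambda_j$, and $q_j$ denotes the state at the $j$-th star. Thus $q_1,\dots,q_k\in\SH$ depend only on $w$.

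We give each star the weight $1/2$, and a letter $(i,\zeta)$ read in state $q$ the weight $\tr(qA_i^2)/(4V)$. Let $P(w)>0$ be the product of the weights in $w$. In every state the weights of all possible next symbols sum to at most one, and no record of depth $k$ is a prefix of another. Hence
\begin{equation}\label{eq:kraft}
\sum_{w\text{ of depth }k}P(w)\le1 .
\end{equation}

Each $\rho\in T$ generates a random word as follows. In block $j$, with current state $q$, consider
\[
E=\{i\in[m]:|g_\rho(i)-g_q(i)|>\lambda_j\}.
\]
If $|E|\le R^2\lambda_j^4$, write a star. Otherwise choose $i\in E$ uniformly at random, write $(i,\zeta)$ with $\zeta$ the sign of $g_\rho(i)-g_q(i)$, and update $q$. By Lemma~\ref{lem:step}, $D(\rho\|q)$ decreases from a value at most $H$, and block $j$ has at most $4H/\lambda_j^2$ letters.

Let $w_k$ be the word up to the $k$-th star. We write $Q_\rho(w)$ for the probability that $w_k=w$, and $\E_\rho$ for expectation over the random choices. We call $\rho$ and a record $w$ of depth $k$ \emph{compatible} if $Q_\rho(w)>0$. In that case
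\begin{equation}\label{eq:weak}
\big|\{i:|g_\rho(i)-g_{q_j}(i)|>\lambda_j\}\big|\le R^2\lambda_j^4\qquad(1\le j\le k).
\end{equation}
The next lemma bounds the information in the records at all depths together.

\begin{lem}\label{lem:info}
For $\rho\in T$, the numbers $I_k(\rho)=\E_\rho\log\big(Q_\rho(w_k)/P(w_k)\big)$ are nonnegative, and
\[
\sum_{k\ge1}\frac{\lambda_k^2}{\ell+k}\,I_k(\rho)\le24H .
\]
\end{lem}

\begin{proof}
Nonnegativity follows from \eqref{eq:kraft} and Jensen's inequality. Each star contributes $\log2$ to $\log(Q_\rho(w_k)/P(w_k))$. In the notation of \eqref{eq:step}, a letter in block $j$ contributes
\[
\log\frac{4V}{|E|\,\nu}\le\log\frac{4V}{R^2\lambda_j^5}+\log\frac{\lambda_j}{\nu}\le4(\ell+j)+\theta .
\]
Suppose that this letter lowers $D(\rho\|q)$ by $\Delta$. By Lemma~\ref{lem:step} and $\lambda_j\le1/2$ we have $1\le4\Delta/\lambda_j^2$ and $\theta\le\Delta/\lambda_j^2$. So the contribution is at most $17(\ell+j)\Delta/\lambda_j^2$.

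Let $d_j\ge0$ be the total decrease of $D(\rho\|q)$ in block $j$. In every realization $\sum_jd_j\le H$ and
\[
\frac{\lambda_k^2}{\ell+k}\log\frac{Q_\rho(w_k)}{P(w_k)}\le4^{-k}+17\sum_{j\le k}4^{j-k}d_j .
\]
Taking expectations and summing over $k$ gives the bound $\frac13+\frac{68}3H\le24H$.
\end{proof}

\subsection{Chaining along tangent lines}

Let $\Phi_u(x)=\Phi(u)+\Phi'(u)(x-u)$ be the tangent of $\Phi$ at $u$. Since $\Phi$ is convex and $\Phi'$ is $2$-Lipschitz,
\begin{equation}\label{eq:tangent}
0\le\Phi(x)-\Phi_u(x)\le(x-u)^2 .
\end{equation}
Moreover, $\Phi_u\equiv0$ for $|u|\le\tau$. Given a record $w$ of depth $k$, define $u_0=0\in\R^m$ and
\[
u_j(i)=g_{q_j}(i)\,\one_{\{|g_{q_j}(i)|>2\lambda_j\}}\qquad(1\le j\le k).
\]
The increments of our chain are the vectors
\[
h_{w,\rho}(i)=\Phi_{u_k(i)}(g_\rho(i))-\Phi_{u_{k-1}(i)}(g_\rho(i)).
\]
They are not determined by $w$, but their dependence on $\rho$ is affine:
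\begin{equation}\label{eq:affine}
h_{w,\rho}(i)=a_w(i)+b_w(i)g_\rho(i),\qquad b_w(i)=\Phi'(u_k(i))-\Phi'(u_{k-1}(i)),
\end{equation}
where $a_w$ also depends only on $w$. To measure their size, set
\begin{align*}
J_w&=\{i:\max\{|u_{k-1}(i)|,|u_k(i)|\}>\tau\},&r_w&=\lambda_k\big(|J_w|^{1/2}+R\big),\\
n_k(\rho)&=\big|\{i:|g_\rho(i)|>\max\{\lambda_k,\tau/2\}\}\big|,&r_k(\rho)&=\lambda_k\big(n_k(\rho)^{1/2}+3R\big).
\end{align*}

\begin{lem}\label{lem:increments}
If $\rho\in T$ is compatible with a record $w$ of depth $k$, then
\[
\|h_{w,\rho}\|_2\le36\lambda_kr_w,\qquad\|b_w\|_2\le18r_w,\qquad r_w\le r_k(\rho).
\]
Moreover, $\Phi(g_\rho(i))=\sum_{k\ge1}h_{w_k,\rho}(i)$ for all $i$ and every realization of the word generated by $\rho$.
\end{lem}

\begin{proof}
Let $E'$ be the union of the sets in \eqref{eq:weak} over $j\in\{k-1,k\}$, $j\ge1$. Then $|E'|\le17R^2\lambda_k^4$. For $i\notin E'$ and $j\in\{k-1,k\}$, the definition of $u_j$ gives
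\begin{equation}\label{eq:close}
|g_\rho(i)-u_j(i)|\le3\lambda_j ,
\end{equation}
where for $j=0$ we use $|g_\rho(i)|\le1$. By \eqref{eq:tangent} and the Lipschitz bound for $\Phi'$, it follows that $|h_{w,\rho}(i)|\le36\lambda_k^2$ and $|b_w(i)|\le18\lambda_k$ outside $E'$. On $E'$ both quantities are at most $4$, and both vanish outside $J_w$. Since $4|E'|^{1/2}\le17R\lambda_k^2$, the first two estimates follow.

If $i\in J_w\setminus E'$, then $|g_{q_j}(i)|>\max\{2\lambda_j,\tau\}$ for some $j\in\{k-1,k\}$ with $j\ge1$. Therefore
\[
|g_\rho(i)|\ge|g_{q_j}(i)|-\lambda_j>\tfrac12|g_{q_j}(i)|>\max\{\lambda_k,\tau/2\}.
\]
Hence $|J_w|^{1/2}\le n_k(\rho)^{1/2}+|E'|^{1/2}\le n_k(\rho)^{1/2}+2R$, which is the third estimate.

Finally, the $k$-th partial sum of the series is $\Phi_{u_k(i)}(g_\rho(i))$. For large $k$ the set $E'$ is empty, so \eqref{eq:tangent} and \eqref{eq:close} show that the partial sums converge to $\Phi(g_\rho(i))$.
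\end{proof}

\begin{lem}\label{lem:radii}
For every $\rho\in T$,
\[
\sum_{k\ge1}r_k(\rho)\lesssim R\sqrt\ell,\qquad\sum_{k\ge1}(\ell+k)\,r_k(\rho)^2\lesssim R^2\ell .
\]
\end{lem}

\begin{proof}
Since $\sum_k\lambda_k^2\one_{\{\lambda_k<|x|\}}\le\frac43x^2$, we have $\sum_k\lambda_k^2n_k(\rho)\le\frac43R^2$, and so $\sum_kr_k(\rho)^2\le9R^2$. Let $k_0=\lceil\log_2(1/\tau)\rceil\lesssim\ell$. The terms with $k\le k_0$ contribute at most $3R\sqrt{k_0}$ to the first sum and at most $9R^2(\ell+k_0)$ to the second. For $k>k_0$ we use $n_k(\rho)\le4R^2/\tau^2$, which gives $r_k(\rho)\le5R\lambda_k/\tau\le5R\,2^{k_0-k}$. These terms contribute at most $5R$ and $CR^2\ell$, respectively.
\end{proof}

\subsection{Bounding the Bernoulli process}

\begin{proof}[Proof of Theorem~\ref{thm:bernoulli}]
Write $G_\rho=\sum_i\gamma_i\Phi(g_\rho(i))$. Since $\gamma_i$ has the law of $\varepsilon_i|\gamma_i|$, Jensen's inequality bounds the Bernoulli average by $\sqrt{\pi/2}\;\E\sup_{\rho\in T}|G_\rho|$, where $\pi$ here is the number.

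Let $\mathcal R_k$ be the set of records of depth $k$ that are compatible with some element of $T$. It is finite, as the block lengths are bounded. For $w\in\mathcal R_k$ put
\[
Z_w=\sup\{\inner{\gamma}{h_{w,\rho}}:\rho\in T\text{ compatible with }w\},\qquad Y_w=\frac{(Z_w-\E Z_w)_+}{36\lambda_kr_w}.
\]
The term $\inner{\gamma}{a_w}$ in \eqref{eq:affine} is centered and does not depend on $\rho$. Thus \eqref{eq:lin1} and Lemma~\ref{lem:increments} give
\begin{equation}\label{eq:mean}
\E Z_w\le\sqrt{2H}\,\|b_w\|_2\le26\sqrt H\,r_w .
\end{equation}
By Lemma~\ref{lem:increments} again, $Z_w$ is a $36\lambda_kr_w$-Lipschitz function of $\gamma$. Gaussian concentration \cite[Theorem 5.6]{BLM} yields $\PP(Y_w>y)\le e^{-y^2/2}$ for $y>0$, and hence $\E e^{Y_w^2/4}\le2$. In view of \eqref{eq:kraft}, the random variables
\[
S_k=\sum_{w\in\mathcal R_k}P(w)e^{Y_w^2/4}
\]
satisfy $\E S_k\le2$.

Now fix $\gamma$ and $\rho\in T$. Jensen's inequality for the random word generated by $\rho$ gives
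\begin{equation}\label{eq:change}
\tfrac14\E_\rho Y_{w_k}^2-I_k(\rho)=\E_\rho\log\frac{P(w_k)\exp(Y_{w_k}^2/4)}{Q_\rho(w_k)}\le\log S_k\le S_k .
\end{equation}
By Lemma~\ref{lem:increments} and \eqref{eq:mean}, every realization of this word satisfies
\[
G_\rho=\sum_{k\ge1}\inner{\gamma}{h_{w_k,\rho}}\le26\sqrt H\sum_{k\ge1}r_k(\rho)+36\sum_{k\ge1}\lambda_kr_k(\rho)Y_{w_k}.
\]
We apply $\E_\rho$ and use the Cauchy--Schwarz inequality, \eqref{eq:change}, and Lemmas~\ref{lem:info} and~\ref{lem:radii}:
\begin{align*}
G_\rho&\lesssim R\sqrt{H\ell}+\Big(\sum_{k\ge1}(\ell+k)r_k(\rho)^2\Big)^{1/2}\Big(\sum_{k\ge1}\frac{\lambda_k^2}{\ell+k}\big(I_k(\rho)+S_k\big)\Big)^{1/2}\\
&\lesssim R\sqrt\ell\,\Big(H+\sum_{k\ge1}4^{-k}S_k\Big)^{1/2}.
\end{align*}
The last expression does not depend on $\rho$. Since $\E S_k\le2$ and $H\ge1$, we conclude that $\E\sup_{\rho\in T}(G_\rho)_+\lesssim R\sqrt{H\ell}$. By the symmetry of $\gamma$ the same bound holds for $(-G_\rho)_+$, and the theorem follows.
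\end{proof}

\end{document}
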